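\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{df}[thm]{Definition}
\newtheorem*{dfn}{Definition}
\newtheorem*{newclaim}{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\Sa}{\mathrm{Sa}}
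\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\II}{{\rm II}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Unique factorization of McDuff factors]{Tensor product decompositions and\\ unique factorization of McDuff factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Krull--Schmidt theorem for $\II_1$ factors. If a nonamenable separable $\II_1$ factor $M$ has finite rank, in a sense expressed by relative amenability, then $M \ovt R$ is a tensor product of finitely many semi-prime McDuff factors, and this factorization is unique up to an automorphism. Fullness is not assumed, and the semi-prime factors need not be known in advance. The theorem applies to every subfactor of a crossed product of an amenable algebra by a graph product of hyperbolic groups. It gives cancellation and uniqueness of tensor roots for these factors. The main step, valid for all McDuff factors, turns a condition on a flip automorphism into an actual tensor product decomposition.
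\end{abstract}

\maketitle

\section{Introduction}

A basic question about tensor products is whether a factor can be broken into indecomposable pieces in only one way. We consider $\II_1$ factors with separable predual and write $R$ for the hyperfinite one. Following Isono and Marrakchi \cite{IM19}, a subfactor $P \subset M$ is a \emph{tensor factor} if $M=P \ovt P^c$, where $P^c=P' \cap M$, and $\TF(M)$ is the set of tensor factors of $M$.

The first uniqueness theorem is due to Ozawa and Popa \cite{OP03} and concerns factors of hyperbolic groups. It has been extended to free products and wreath products \cite{Is16}, to lattices in products of rank one groups \cite{DHI17}, to compact actions of higher rank lattices \cite{IM19} and to exact acylindrically hyperbolic groups \cite{Ch26}, among many other cases. In these theorems the prime factors are either given in advance or attached to subgroups, and the proof moves an arbitrary tensor factor onto a visible one. For a factor that comes with no such list, the main general result is \cite[Theorem A]{IM19}: a full factor has only countably many tensor factors up to stable unitary conjugacy.

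Without fullness, unitary conjugacy is too fine a relation. By \cite[Theorem B]{Ho15}, a tensor product of two non-full factors always has a second decomposition which is not stably unitarily conjugate to the first. One should therefore disregard amenable tensor factors and allow all automorphisms. A nonamenable factor is \emph{semi-prime} if it is not a tensor product of two nonamenable factors. The statement to aim for is that $M \ovt R$ has only one factorization into semi-prime McDuff factors. A statement of this kind is proved in \cite[Theorem F]{IM19} for compact minimal actions of higher rank lattices; see also \cite{Is17} for infinite tensor products. The purpose of this paper is to derive it from a finiteness condition alone, in the manner of the Krull--Schmidt theorem.

\begin{dfn}
The \emph{rank} $\rk(M)$ of a finite factor $M$ is the smallest $r \in \{0,1,\dots,\infty\}$ with the following property. For every finite factor $N$ and every decomposition $M \ovt N=X_1 \ovt \cdots \ovt X_n$, all but at most $r$ of the $X_i$ are amenable relative to $N$.
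\end{dfn}

Factors of finite rank are stable under tensor products and under passing to tensor factors. Some finiteness condition is needed, since there are full factors \cite[Section 9]{IM19}, and even property (T) factors \cite{CDI26}, with $M \cong M \ovt M$. Our proof has two parts.

\subsubsection*{Compatibility of flips.} As in \cite{IM19}, we attach to $X \in \TF(M)$ the automorphism $\sigma_X$ of $\widehat{M}=M \ovt M$ which exchanges the two copies of $X$. In that paper flips are located by $\mathrm{W}^*$-rigidity theorems for $\widehat{M}$. Here we compare them with one another. A maximality argument shows that if $M$ has finite rank, then $\sigma_X$ preserves $\widehat{P}=P \ovt P$ up to relative amenability, for all $P,X \in \TF(M)$.

\subsubsection*{Splitting of tensor factors.} This compatibility suggests that $P$ has one part inside $X$ and one part inside $X^c$. It does not provide any subalgebra, and $P \cap X$ may well be trivial. We first construct the two parts as semifinite algebras, from a tower of basic constructions and the continuous core of its limit. We then bring them back inside $M$ with the approximation techniques of Connes \cite{Co76} and Haagerup \cite{Ha85}.

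\bigskip

We now state the results. We write $P \lessdot Q$ when $P$ is amenable relative to $Q$, and $P \approx Q$ when also $Q \lessdot P$. We put $P_I=\ovt_{i \in I} P_i$.

\begin{letterthm} \label{main}
Let $M$ be a nonamenable $\II_1$ factor of finite rank. Then
$$M \ovt R=P_1 \ovt \cdots \ovt P_n$$
for some semi-prime McDuff factors $P_1,\dots,P_n$. Every such decomposition has the following properties.
\begin{itemize}
\item[$(\rm i)$] If $M \ovt R=X \ovt Y$, there is a partition $I \sqcup J=\{1,\dots,n\}$ with $X \approx P_I$ and $Y \approx P_J$. If $X$ and $Y$ are nonamenable and McDuff, there is $\theta \in \Aut(M \ovt R)$ with $\theta(X)=P_I$ and $\theta(Y)=P_J$.
\item[$(\rm ii)$] If $M \ovt R=Q_1 \ovt \cdots \ovt Q_m$ with each $Q_j$ semi-prime and McDuff, then $m=n$ and, after reordering, there is $\theta \in \Aut(M \ovt R)$ with $\theta(Q_i)=P_i$ for all $i$.
\end{itemize}
\end{letterthm}

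In other words, the isomorphism classes of McDuff factors of finite rank form a free commutative monoid under tensor product, with unit $R$. Every strongly prime factor in the sense of \cite{Is16} has rank one. The next result, a consequence of the dichotomy theorems of Popa--Vaes \cite{PV12} and Vaes \cite{Va13}, provides many more examples.

\begin{letterthm} \label{examples}
Let $G$ be a graph product of $d$ countable groups, each of which is hyperbolic or amenable. Let $G \curvearrowright B$ be a trace preserving action on an amenable tracial von Neumann algebra. Then every $\II_1$ subfactor of a corner of $B \rtimes G$ has rank at most $d$.
\end{letterthm}

Thus Theorem \ref{main} applies to all subfactors of tensor products of free group factors. It also applies to all factors $B \rtimes \Lambda$, where $B$ is amenable and $\Lambda$ is a subgroup of a right-angled Artin group, a finitely generated Coxeter group, or a lattice in a product of rank one simple Lie groups (Example \ref{ME}). No freeness or spectral gap is required of the action. For full factors, several consequences can be stated without $R$.

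\begin{lettercor} \label{cancellation}
Let $M$, $N$, $N'$ and $P_1,\dots,P_n$ be $\II_1$ factors of finite rank.
\begin{itemize}
\item[$(\rm i)$] If $M \ovt N \cong M \ovt N'$, or if $N^{\ovt k} \cong N'^{\ovt k}$ for some $k \geq 1$, then $N \ovt R \cong N' \ovt R$. If moreover $N$ and $N'$ are full, they are stably isomorphic.
\item[$(\rm ii)$] If each $P_i$ is full and each $P_i \ovt R$ is semi-prime, then every tensor factor of $P_1 \ovt \cdots \ovt P_n$ is stably unitarily conjugate to some $P_I$.
\end{itemize}
\end{lettercor}

The main step is the following splitting theorem, in which there is no assumption on the rank.

\begin{letterthm} \label{splitting}
Let $M=X \ovt Y$ be a $\II_1$ factor and let $P \in \TF(M)$ be McDuff. If $\sigma_X(\widehat{P}) \lessdot \widehat{P}$ in $\widehat{M}$, then $P=A \ovt B$ for some subfactors $A \lessdot X$ and $B \lessdot Y$.
\end{letterthm}

The hypothesis clearly holds when $P=A \ovt B$ with $A \subset X$ and $B \subset Y$, so Theorem \ref{splitting} is a converse up to amenability. We do not settle unique prime factorization for arbitrary full factors. In particular, we do not know whether the hypothesis of Theorem \ref{splitting} is automatic in infinite rank, nor whether $P \ovt R$ is semi-prime for every full prime $\II_1$ factor $P$.

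\tableofcontents

\section{Preliminaries}

\subsection*{Conventions}
All von Neumann algebras have separable predual. A \emph{tracial algebra} is one equipped with a faithful normal tracial state $\tau$. It is \emph{$R$-stable} if it is isomorphic to its tensor product with $R$ in a trace preserving way. We put $R^\infty=R \ovt \B(\ell^2)$. We denote by $\Sa(A)$ the set of self-adjoint contractions of $A$. Distances in tracial algebras refer to $\|\cdot\|_2$, and $F \subset_\eps A$ means that $\dist(x,A) \leq \eps$ for all $x \in F$. The trace preserving conditional expectation onto $A$ is $\mathrm{E}_A$.

If $P \in \TF(M)$ and $P \subset A \subset M$, then $A=P \ovt (P' \cap A)$ by \cite{GK96}. Hence commuting tensor factors generate a tensor factor. In a tensor power of $M$, the $i$-th copy of a subalgebra $P$ is denoted by $P_i$ when no confusion is possible.

\subsection*{Bimodules}
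We write $\prec$ for weak containment, $\sim$ for weak equivalence, $\otimes_B$ for Connes' fusion and $\boxtimes$ for the external tensor product. A vector $\xi$ in an $A$-$B$-bimodule defines a functional $a \otimes b\op \mapsto \langle a\xi b,\xi \rangle$ on $A \odot B\op$. Its restrictions to $A$ and $B$ are the left and right \emph{marginals} of $\xi$. If $\cH$ is a faithful right $B$-module, the commutant $\cL(\cH)$ of the right action satisfies $\rL^2(\cL(\cH))=\cH \otimes_B \overline{\cH}$, and $\overline{\cH} \otimes_{\cL(\cH)} \cH=\rL^2(B)$. For $B \subset A$, the basic construction $\langle A,B \rangle$ is $\cL(\rL^2(A)_B)$. We use the following facts; see \cite{AD95} and \cite[Section 2]{IM19}.
\begin{itemize}
\item[(B1)] Weak containment is preserved by fusion, conjugation, external tensor products and restriction to subalgebras.
\item[(B2)] If $A$ and $B$ are factors, the coarse bimodule is weakly contained in every nonzero $A$-$B$-bimodule. If $A$ is amenable, every $A$-$B$-bimodule is weakly contained in the coarse one.
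\item[(B3)] For $B \subset A$, we have $\rL^2(B) \prec \rL^2(A)$ as $B$-bimodules if and only if there is a conditional expectation from $A$ onto $B$, not necessarily normal \cite{BMO19}, \cite[Theorem 2.1]{IM19}.
\item[(B4)] If $\cH \prec \cK$, every vector state $\psi$ of $\cH^{\oplus \infty}$ is a pointwise limit of vector states of $\cK^{\oplus \infty}$. These form a convex set. So by Mazur's lemma, we can approximate in norm both marginals of $\psi$ and finitely many of the functionals $\psi(\,\cdot \otimes b\op) \in A_*$.
\end{itemize}

\subsection*{Relative amenability of tensor factors}
Let $M$ be a $\II_1$ factor. For a subalgebra $Z \subset M$, put $\cH_Z=\rL^2(M) \otimes_Z \rL^2(M)$. If $P \in \TF(M)$, then $\cH_P$ is the external tensor product of $\rL^2(P)$ and the coarse $P^c$-bimodule. Therefore
$$\cH_P \otimes_M \cH_P \sim \cH_P \prec \rL^2(M).$$
As in \cite{IM19}, $Z \lessdot P$ means that $\rL^2(Z) \prec \cH_P$ as $Z$-bimodules. For $P,Q \in \TF(M)$, we say that $P$ is \emph{orthogonal} to $Q$, and write $P \perp Q$, if $P \lessdot Q^c$. We do not claim that this relation is symmetric in general (see Lemma \ref{symmetry}).

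\begin{lem} \label{calculus}
Let $P,Q,W \in \TF(M)$.
\begin{itemize}
\item[$(\rm i)$] $P \lessdot Q$ if and only if $\cH_P \prec \cH_Q$. In particular, $\lessdot$ is transitive on $\TF(M)$.
\item[$(\rm ii)$] If $Q$ and $W$ commute, $P \perp Q$ and $P \perp W$, then $P \perp Q \ovt W$.
\item[$(\rm iii)$] If $P \perp Q$ and $\alpha \in \Aut(M)$ is the identity on $Q^c$, then $\alpha(P) \approx P$.
\item[$(\rm iv)$] The relations $P \lessdot Q$ and $P \perp Q$ are unchanged when $M$ is replaced by $M \ovt N$, and $P \perp Q$ implies $P \ovt N \perp Q$.
\item[$(\rm v)$] If $P$ and $Q$ commute and $Q$ is amenable, then $P \ovt Q \approx P$.
\end{itemize}
\end{lem}
\begin{proof}
If $P \lessdot Q$, then
$$\cH_P=\rL^2(M) \otimes_P \rL^2(P) \otimes_P \rL^2(M) \prec \cH_P \otimes_M \cH_Q \otimes_M \cH_P \prec \cH_Q.$$
The converse holds because $\cH_P$ contains $\rL^2(P)$. This proves (i). For (ii), we have $\cH_P \sim \cH_P \otimes_M \cH_P \prec \cH_{Q^c} \otimes_M \cH_{W^c}$, and the last bimodule is a multiple of $\cH_{(Q \ovt W)^c}$. For (iii), we have $\cH_P \sim \cH_{Q^c} \otimes_M \cH_P \otimes_M \cH_{Q^c}$, and $\cH_{Q^c}$ is unchanged when one of its two actions is twisted by $\alpha$. Items (iv) and (v) follow from (B1) and (B2).
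\end{proof}

\subsection*{Almost central states}
If $\omega$ is a normal state on $\cL$, we denote by $\omega^{1/2}$ its vector in the positive cone of $\rL^2(\cL)$.

\begin{lem} \label{central states}
Let $\cL$ be a von Neumann algebra.
\begin{itemize}
\item[$(\rm i)$] Let $\eta$ be a unit vector in an $\cL$-bimodule, with left marginal $\omega$. Then $\|[x,\omega^{1/2}]\| \leq 2\|[x,\eta]\|^{1/2}$ for all $x \in \Sa(\cL)$.
\item[$(\rm ii)$] Let $Z \subset A \subset \cL$, with $A$ tracial. Suppose that $\rL^2(A) \otimes_Z \rL^2(A) \prec \rL^2(\cL)$ as $A$-bimodules. Then there are faithful normal states $\omega_n$ on $\cL$ with $\omega_n|_A=\tau$ and $\|[z,\omega_n^{1/2}]\| \to 0$ for all $z \in Z$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Put $u=e^{\ri x}$. By the joint spectral calculus of the left and right actions of $x$, we have $\sin(1) \|[x,\zeta]\| \leq \|[u,\zeta]\| \leq \|[x,\zeta]\|$ for every vector $\zeta$. The Powers--St\o rmer inequality gives $\|[u,\omega^{1/2}]\|^2 \leq \|u\omega u^*-\omega\| \leq 2\|[u,\eta]\|$.

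(ii) Apply (B4) to the vector $1 \otimes 1$ and use (i). We get normal states $\omega$ which almost commute with a given finite subset of $\Sa(Z)$ and satisfy $\omega|_A=\tau(h\,\cdot)$ with $\|h-1\|_1$ small. After a small perturbation they are faithful. Put $b=\min(1,h^{-1/2})$, and add to $\omega(b \cdot b)$ a normal positive extension of $\tau((1-h)_+\,\cdot)$. The result is faithful, restricts to $\tau$, and is close to $\omega$ because $\omega((1-b)^2) \leq \|h-1\|_1$. We conclude by $\|\cdot\|_2$-separability of $Z$.
\end{proof}

\section{Couplings and approximate unitary conjugacy}

In this section we show how weak containment of bimodules produces embeddings and unitaries. The arguments are relative versions of those used in \cite{Co76} and \cite{Ha85} to prove that injective $\II_1$ factors are hyperfinite.

\begin{df}
Let $\varphi$ and $\psi$ be faithful normal states on $A$ and $B$. A \emph{coupling} from $(A,\varphi)$ to $(B,\psi)$ is a vector $\xi$ in an $A$-$B$-bimodule, with marginals $\varphi$ and $\psi$. It is \emph{of class} $\cH$ if that bimodule is weakly contained in $\cH$. We put $d_\xi(x,y)=\|x\xi-\xi y\|$. On a tracial algebra, the state is always the trace.
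\end{df}

The conjugate vector $\overline{\xi}$ is a coupling of class $\overline{\cH}$, and $d_{\overline{\xi}}(y,x)=d_\xi(x,y)$ for self-adjoint $x$ and $y$. A trace preserving embedding $\phi : A \to B$ makes $\rL^2(B)$ an $A$-$B$-bimodule, denoted by $\rL^2(\phi)$. Its vector $1$ is a coupling with $d_1(x,\phi(x))=0$.

\begin{lem} \label{composition}
Let $\xi$ be a coupling of class $\cH$ from $(A,\varphi)$ to $(B,\psi)$, and $\eta$ a coupling of class $\cK$ from $(B,\psi)$ to $(C,\chi)$. There is a coupling $\xi \circ \eta$ of class $\cH \otimes_B \cK$ from $(A,\varphi)$ to $(C,\chi)$ such that
$$d_{\xi \circ \eta}(x,z) \leq d_\xi(x,y)+\|[y,\psi^{1/2}]\|+d_\eta(y,z) \qquad (x \in A,\ y \in B,\ z \in C).$$
\end{lem}
\begin{proof}
Consider the isometries $V : \psi^{1/2}b \mapsto \xi b$ and $W : b\psi^{1/2} \mapsto b\eta$ on $\rL^2(B)$. They are right and left $B$-linear respectively. Put
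$$\xi \circ \eta=(V \otimes W)\psi^{1/2}=(1 \otimes W)\xi=(V \otimes 1)\eta.$$
The last two expressions give the marginals. For the inequality, compare successively $(1 \otimes W)x\xi$, $(V \otimes W)\psi^{1/2}y$, $(V \otimes W)y\psi^{1/2}$ and $(V \otimes 1)\eta z$.
\end{proof}

The next lemma is Connes' joint distribution trick \cite{Co76}, with all spectral projections kept at once.

\begin{lem} \label{flatten}
Let $(\cL,\Tr)$ be semifinite and let $\omega$ be a faithful normal state on $\cL$. Put $\widetilde{\cL}=\cL \ovt R^\infty$. There is a projection $p \in \widetilde{\cL}$ of trace $1$ such that $N=p\widetilde{\cL}p$ is $R$-stable, the vector $p \in \rL^2(\widetilde{\cL})p$ is a coupling from $(\cL,\omega)$ to $N$, and
$$d_p(x,pxp)^2 \leq \|[x,\omega^{1/2}]\| \qquad (x \in \Sa(\cL)).$$
\end{lem}
\begin{proof}
Write $\omega=\Tr(h^2\,\cdot)$ with $h \geq 0$, and put $e_s=1_{(s,\infty)}(h^2)$. Embed $\rL^\infty(\R_+)$, with Lebesgue measure, in the first leg of $R^\infty \cong R^\infty \ovt R$. Let $p=(e_s)_s \in \cL \ovt \rL^\infty(\R_+)$. Then $N$ is $R$-stable and $\Tr(xp)=\int \Tr(xe_s)\,ds=\omega(x)$ for $x \in \cL$.

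Let $\mu$ be the measure on $(0,\infty)^2$ given by $\mu(E \times F)=\Tr(x1_E(h)x1_F(h))$. Then
$$2d_p(x,pxp)^2=\|[x,p]\|_2^2=\int |a^2-b^2|\,d\mu(a,b) \leq \|[x,h]\|_2\,\|xh+hx\|_2 \leq 2\|[x,h]\|_2. \qedhere$$
\end{proof}

The following is a variant of \cite[Theorem 4.2]{Ha85}. We need it for algebras with a center and with a separate estimate for each element, so we give a proof.

\begin{lem} \label{unitary}
Let $N$ be an $R$-stable tracial algebra and $\xi$ a coupling of class $\rL^2(N)$ from $N$ to itself. Let $x_k,y_k \in \Sa(N)$ and $\delta_k>0$, for finitely many $k$, satisfy $d_\xi(x_k,y_k) \leq \delta_k$. Then there is a unitary $u \in N$ with $\|x_ku-uy_k\|_2 \leq 5\delta_k^{1/3}$ for all $k$.
\end{lem}
\begin{proof}
By (B4), there are $a_1,\dots,a_m \in N$ such that $\sum_i \|x_ka_i-a_iy_k\|_2^2 < 4\delta_k^2$ for all $k$, and such that $h=\sum_i a_ia_i^*$ and $h'=\sum_i a_i^*a_i$ are as close to $1$ in $\|\cdot\|_1$ as we wish. Replacing $a_i$ by $\min(1,h^{-1/2})\,a_i \min(1,h'^{-1/2})$, we may also assume that $h,h' \leq 1$.

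Let $c_1,\dots,c_m$ be $*$-free circular elements of variance $1$, and put $g=\sum_i a_i \otimes c_i$. Then $\|x_kg-gy_k\|_2 \leq 2\delta_k$. The moment $\tau((g^*g)^l)$ is a sum over the non-crossing pairings of $2l$ points. Each term is the trace of an element built from $1$ by taking products and applying the maps $b \mapsto \sum_i a_iba_i^*$ and $b \mapsto \sum_i a_i^*ba_i$. These maps are contractions for $\|\cdot\|_\infty$ and $\|\cdot\|_1$, so each term tends to $1$ as $h,h' \to 1$. Thus the distribution of $|g|$ tends to the quarter-circle law, whose density is at most $2/\pi$. We may therefore assume that $\tau(1_{[0,r_k]}(|g|)) \leq r_k$, where $r_k=\delta_k^{2/3}$.

Write $g=u|g|$ with $u$ unitary, and put $g_k=u\min(1,|g|/r_k)$. Then $\|u-g_k\|_2 \leq r_k^{1/2}$. The matrix $\left(\begin{smallmatrix} 0 & g_k \\ g_k^* & 0 \end{smallmatrix}\right)$ is an $r_k^{-1}$-Lipschitz function of $\left(\begin{smallmatrix} 0 & g \\ g^* & 0 \end{smallmatrix}\right)$. Taking commutators with $x_k \oplus y_k$ gives $\|x_kg_k-g_ky_k\|_2 \leq 2\delta_k/r_k$. Hence $\|x_ku-uy_k\|_2 \leq 4\delta_k^{1/3}$.

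Finally, the $c_i$ can be realized in an ultrapower of $R$ \cite{Vo91}. Since $N$ is $R$-stable, the inclusion of $N$ in its ultrapower extends to a trace preserving embedding of $N \ovt \{c_1,\dots,c_m\}''$. It remains to lift $u$ to a sequence of unitaries of $N$.
\end{proof}

\begin{prop} \label{embedding}
Let $Z$ be a tracial algebra, $N$ a McDuff factor and $\cH$ a $Z$-$N$-bimodule such that
$$\rL^2(Z) \prec \cH \otimes_N \overline{\cH} \qquad \text{and} \qquad \overline{\cH} \otimes_Z \cH \prec \rL^2(N).$$
Then there is a trace preserving embedding $\phi : Z \to N$ with $\rL^2(\phi) \prec \cH$.
\end{prop}
\begin{proof}
Apply Lemma \ref{central states}(ii) to $Z=A \subset \cL=\cL(\cH)$, and Lemma \ref{flatten} to the resulting states. Each corner $p\widetilde{\cL}p$ is identified with $N \ovt qR^\infty q$ for a finite projection $q \in R^\infty$, in such a way that $\rL^2(\widetilde{\cL})p \cong \cH \boxtimes \rL^2(R^\infty)q$. Write $N=N_0 \ovt R$ and identify $R \ovt qR^\infty q$ with $R$. Then $p\widetilde{\cL}p$ becomes $N$, and by (B2) the bimodule $\rL^2(\widetilde{\cL})p$ is weakly contained in $\cH$.

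Fix a dense sequence $(x_k)$ in $\Sa(Z)$. We have obtained couplings $\zeta_n$ of class $\cH$ and unital completely positive trace preserving maps $T_n : Z \to N$ such that
$$\langle x\zeta_ny,\zeta_n \rangle=\tau(T_n(x)y) \qquad \text{and} \qquad d_{\zeta_n}(x_k,T_n(x_k)) \leq 2^{-n} \quad (k \leq n).$$
The coupling $\overline{\zeta_n} \circ \zeta_{n+1}$ is of class $\rL^2(N)$. By Lemmas \ref{composition} and \ref{unitary}, we can successively replace $\zeta_{n+1}$ by $\zeta_{n+1}u$ and $T_{n+1}$ by $\Ad(u^*) \circ T_{n+1}$, for a unitary $u \in N$, so that $\|T_n(x_k)-T_{n+1}(x_k)\|_2 \leq 5 \cdot 2^{(1-n)/3}$ for $k \leq n$. Then $T_n$ converges pointwise to a unital completely positive trace preserving map $\phi$. It preserves $\|\cdot\|_2$, so it is a $*$-homomorphism. The first formula above shows that $\rL^2(\phi) \prec \cH$.
\end{proof}

\begin{prop} \label{conjugation}
Let $P \in \TF(M)$ be McDuff and let $Z \subset M$ be a subalgebra with $\cH_Z \prec \cH_P$. For every finite set $F \subset \Sa(Z)$ and every $0<\eta \leq 1$, there is a unitary $u \in M$ such that $uFu^* \subset_\eta P$ and
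$$\|uzu^*-z\|_2 \leq 7(\eta+\dist(z,P))^{1/3} \qquad (z \in F).$$
\end{prop}
\begin{proof}
The bimodule ${}_Z\rL^2(M)_P$ satisfies the assumptions of Proposition \ref{embedding}. Indeed $\rL^2(Z) \subset \cH_Z \prec \cH_P \prec \rL^2(M)$, and $\rL^2(M)$ is a multiple of $\rL^2(P)$ as a $P$-bimodule. Let $\phi : Z \to P$ be the resulting embedding. The vector $1 \otimes 1 \otimes 1$ in
$$\rL^2(M) \otimes_Z \rL^2(\phi) \otimes_P \rL^2(M) \prec \cH_Z \otimes_M \cH_P \prec \rL^2(M)$$
is a coupling from $M$ to itself with $d(z,\phi(z))=0$ for $z \in Z$. By Lemma \ref{unitary}, there is a unitary $u_0 \in M$ with $\|u_0zu_0^*-\phi(z)\|_2 \leq \eta$ for $z \in F$.

Now view $u_0 \in \rL^2(M)$ as a coupling from $P$ to itself. It is of class $\rL^2(P)$, and $d_{u_0}(\phi(z),\mathrm{E}_P(z)) \leq \eta+\dist(z,P)$. Lemma \ref{unitary} gives a unitary $v \in P$ with $\|v^*\phi(z)v-\mathrm{E}_P(z)\|_2 \leq 5(\eta+\dist(z,P))^{1/3}$. Take $u=v^*u_0$.
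\end{proof}

\begin{cor} \label{isomorphism}
If $P,Q \in \TF(M)$ are McDuff and $P \approx Q$, then $P \cong Q$.
\end{cor}
\begin{proof}
This is an intertwining argument in the style of Elliott. Fix dense sequences $(x_n)$ in $\Sa(P)$ and $(y_n)$ in $\Sa(Q)$, and numbers $\delta_n>0$ decreasing to $0$ fast enough. We construct unitaries $u_n$ and increasing finite sets $E_n \subset \Sa(P)$, with $x_n \in E_n$, such that:
\begin{itemize}
\item $u_nE_nu_n^* \subset_{\delta_n} Q$;
\item $\|u_{n+1}xu_{n+1}^*-u_nxu_n^*\|_2 \leq 2^{-n}$ for $x \in E_n$;
\item each of $y_1,\dots,y_n$ is within $2^{-n}$ of $u_{n+1}E_{n+1}u_{n+1}^*$.
\end{itemize}
Start with $u_0=1$ and $E_0=\emptyset$. Given $u_n$ and $E_n$, apply Proposition \ref{conjugation} with $Z=Q$ and target $u_nPu_n^*$. We get a unitary $v$ which almost commutes with $\mathrm{E}_Q(u_nE_nu_n^*)$, hence with $u_nE_nu_n^*$, and such that $y_1,\dots,y_n$ almost lie in $P'=v^*u_nPu_n^*v$. Let $E_{n+1}$ consist of $E_n$, $x_{n+1}$ and the elements $\mathrm{E}_P(u_n^*vy_kv^*u_n)$ for $k \leq n$. With the possible exception of $x_{n+1}$, the unitary $v^*u_n$ conjugates all of them close to $Q$. Apply Proposition \ref{conjugation} with $Z=P'$, target $Q$ and $\eta=\delta_{n+1}$ to get $w$, and put $u_{n+1}=wv^*u_n$. All errors are bounded by a universal function of $\delta_n$ which tends to $0$, so the three conditions hold. The pointwise limit of $\Ad(u_n)|_P$ is an isomorphism onto $Q$.
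\end{proof}

\section{Idempotent bimodules}

In this section we realize an idempotent bimodule by an inclusion. The model case is $X=A \ovt B$ and $\cK=\cH_A$, where one can take $\cC=A \ovt \B(\rL^2(B))$. The point is to construct $\cC$ when no such $A$ and $B$ are available.

\begin{prop} \label{idempotent}
Let $X$ be a $\II_1$ factor and $\cK$ a nonzero separable $X$-bimodule with $\overline{\cK} \cong \cK$ and $\cK \otimes_X \cK \sim \cK \prec \rL^2(X)$. Then $X$ is contained in a semifinite von Neumann algebra $\cC$ such that
\begin{itemize}
\item[$(\rm i)$] $\rL^2(\cC) \sim \cK$ as $X$-bimodules;
\item[$(\rm ii)$] $\rL^2(\cC) \prec \rL^2(\cC) \otimes_X \rL^2(\cC)$ as $\cC$-bimodules.
\end{itemize}
\end{prop}
\begin{proof}
Let $\cK_n$ be the $n$-th fusion power of $\cK$, with $\cK_0=\rL^2(X)$, and put $L_n=\cL(\cK_n)$. These are semifinite factors, and $x \mapsto x \otimes 1$ gives a tower $X=L_0 \subset L_1 \subset \cdots$. For $n \geq 1$, both $\cK_n$ and $\rL^2(L_n)=\cK_n \otimes_X \overline{\cK_n}$ are weakly equivalent to $\cK$ as $X$-bimodules.

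\emph{Step 1: a representation of the tower.} Fix a $*$-strongly dense sequence $(b_j)_{j \geq 1}$ in the unit ball of $X$, with $b_1=1$. For states on $L_n \odot X\op$, put
$$D_n(\psi,\psi')=\|(\psi-\psi')(1 \otimes \cdot\,)\|+\sum_j 2^{-j}\|(\psi-\psi')(\,\cdot \otimes b_j\op)|_{L_n}\|.$$
Let $\psi_0$ be a vector state of $\cK$ and let $\eps>0$. We have $\cK_{n+1} \prec \cK_{n+2}$ as $L_n$-$X$-bimodules. So by (B4) we can inductively choose vector states $\psi_n$ of $\cK_{n+1}^{\oplus \infty}$, viewed on $L_n \odot X\op$, with $D_n(\psi_{n+1},\psi_n) \leq 2^{-n}\eps$.

Let $\psi$ be a pointwise cluster point of $(\psi_n)$ on $\bigcup_k L_k \odot X\op$. Its marginals on each $L_k$ and on $X\op$ are norm limits of normal states. Hence its GNS space is separable and carries commuting normal actions of $L_k$ and $X\op$. As an $X$-bimodule it is weakly contained in $\cK$, because every $\cK_{n+1}$ is. Moreover $D_0(\psi,\psi_0) \leq 2\eps$. By the Cauchy--Schwarz inequality, $\psi$ therefore tends to $\psi_0$ pointwise on $X \odot X\op$ as $\eps \to 0$.

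Let $\cG$ be the direct sum of these GNS spaces, where $\psi_0$ comes from a countable dense set of unit vectors and $\eps \in \{1,\frac12,\frac13,\dots\}$. Then $\cG \sim \cK$ as $X$-bimodules. Let $\cN$ be the weak closure of $\bigcup_k L_k$ acting on $\cG$, so that $\cG$ is an $\cN$-$X$-bimodule.

\emph{Step 2: we have $\rL^2(\cN) \prec \rL^2(\cN) \otimes_X \rL^2(\cN)$.} Consider the $\cN$-$X$-bimodules $\cH^k=\rL^2(\cN) \otimes_{L_k} \cK_k$. Then $\cH^0=\rL^2(\cN)$ and $\cL(\cH^k)=\langle \cN,L_k \rangle$. Also
$$\cH^k=\cH^{k+1} \otimes_X \overline{\cK_{k+1}} \otimes_{L_k} \cK_k=\cH^{k+1} \otimes_X \overline{\cK}.$$
It follows that $\cH^k \cong \cH^{k+2} \otimes_X \cK \otimes_X \cK \sim \cH^{k+2} \otimes_X \cK \cong \cH^{k+1}$. Thus $\cH^k \prec \cH^0$ for all $k$. By Arveson's extension theorem, there is a unital completely positive map $\B(\cH^0) \to \B(\cH^k)$ which is bimodular for $\cN$ and $X\op$. It restricts to an $\cN$-bimodular map $\langle \cN,X \rangle \to \langle \cN,L_k \rangle$. The algebras $\langle \cN,L_k \rangle$ decrease to $\cN$, so a cluster point of these maps is a conditional expectation from $\langle \cN,X \rangle$ onto $\cN$. Now apply (B3).

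\emph{Step 3: we have $\cK \prec \rL^2(\cN)$ as $X$-bimodules.} By Step 2, and since $\cG \prec \rL^2(X)$ as an $X$-bimodule, we have
$$\cG \prec \rL^2(\cN) \otimes_X \rL^2(\cN) \otimes_\cN \cG=\rL^2(\cN) \otimes_X \cG \prec \rL^2(\cN)$$
as $\cN$-$X$-bimodules. Restrict to $X$ and use $\cK \sim \cG$.

\emph{Step 4: modular twists.} Fix a faithful normal state $\varphi$ on $\cN$ and put $\xi=\varphi^{1/2}$. Let $\rL^2(\cN)_t$ be $\rL^2(\cN)$ with the right action twisted by $\sigma_t^\varphi$. We show that $\rL^2(\cN)_t \prec \cK$ as $X$-bimodules.

Let $\Delta$ be the modular operator of $\varphi$, let $e_n$ be the projection onto $\overline{L_n\xi}$, and let $\Delta_n$ be the modular operator of $\varphi|_{L_n}$ on this space. For $b,z \in L_k$, we claim that
\begin{equation} \label{martingale}
\langle \Delta_n^{1/2+\ri t}b\xi,z\xi \rangle \to \langle \Delta^{1/2+\ri t}b\xi,z\xi \rangle.
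\end{equation}
This is a classical martingale argument (compare \cite{Ar77}). The quadratic form of $\Delta_n$ is the restriction of that of $\Delta$ to the graph closure of $L_n\xi$, and $\bigcup_n L_n\xi$ is a core for $\Delta^{1/2}$. For every vector $\eta$, the vector $(1+\Delta_n)^{-1}e_n\eta$ is the projection of $(1+\Delta)^{-1}\eta$ onto that closure, for the graph norm. So $f(\Delta_n)e_n \to f(\Delta)$ strongly for all $f \in C_0([0,\infty))$. The spectral interval $(s,\infty)$ contributes at most $s^{-1/2}\|b^*\xi\|\|z^*\xi\|$ to either side of \eqref{martingale}. This proves the claim.

For $x \in L_k$ and $a,b \in X$, the coefficient of $x\xi \in \rL^2(\cN)_t$ is
$$\langle a\,x\xi\,\sigma_t^\varphi(b),x\xi \rangle=\langle \Delta^{1/2+\ri t}b\xi,x^*a^*x\xi \rangle.$$
By \eqref{martingale}, it is the limit of the corresponding coefficients of $\rL^2(L_n)_t$. Since $L_n$ is semifinite, its modular automorphisms are inner, so $\rL^2(L_n)_t \cong \rL^2(L_n) \sim \cK$. The vectors $x\xi$ are dense, and Step 4 follows.

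\emph{Step 5: the core.} Let $\cC=\cN \rtimes_{\sigma^\varphi} \R$, which is semifinite. As an $\cN$-bimodule, $\rL^2(\cC)=\int^\oplus \rL^2(\cN)_t\,dt$. So $\rL^2(\cC) \prec \cK$ by Step 4. The algebra $\cN$ is the fixed point algebra of the dual action on $\cC$. Likewise $\cC$ is the fixed point algebra of an action of $\R$ on $\langle \cC,\cN \rangle=\cN \ovt \B(\rL^2(\R))$. As $\R$ is amenable, there are conditional expectations $\cC \to \cN$ and $\langle \cC,\cN \rangle \to \cC$. By (B3),
$$\rL^2(\cN) \prec \rL^2(\cC) \qquad \text{and} \qquad \rL^2(\cC) \prec \rL^2(\cC) \otimes_\cN \rL^2(\cC).$$
The first relation and Step 3 complete the proof of (i). The second relation and Step 2 give (ii).
\end{proof}

\section{Splitting of tensor factors}

In this section we prove Theorem \ref{splitting}. We fix $M=X \ovt Y$ and a McDuff factor $P \in \TF(M)$ with $\sigma_X(\widehat{P}) \lessdot \widehat{P}$. By Lemma \ref{calculus}, we may replace $X$ and $Y$ by their tensor products with two new copies of $R$. So we assume that $X$ and $Y$ are McDuff. Define
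$$j : M \to \widehat{M}, \qquad j(x)=\sigma_Y(x \otimes 1),$$
so that $j$ sends $X$ to $X_1$ and $Y$ to $Y_2$. Let $\cK_X$ and $\cK_Y$ be $\cH_P$ viewed as an $X$-bimodule and as a $Y$-bimodule.

\begin{lem} \label{factorization}
We have $\sigma_Y(\widehat{P}) \approx \widehat{P}$ and $\cH_P \sim \cK_X \boxtimes \cK_Y$. Both $\cK_X$ and $\cK_Y$ satisfy the assumptions of Proposition \ref{idempotent}.
\end{lem}
\begin{proof}
Since $\sigma_X$ is an involution and $\sigma_X\sigma_Y$ preserves $\widehat{P}$, we have $\sigma_Y(\widehat{P})=\sigma_X(\widehat{P}) \approx \widehat{P}$. Thus $\cH_{\sigma_Y(\widehat{P})} \sim \cH_{\widehat{P}}=\cH_P \boxtimes \cH_P$. Restrict both actions along $j$. The left hand side becomes a multiple of $\cH_P$ and the right hand side becomes $\cK_X \boxtimes \cK_Y$. From $\cH_P \otimes_M \cH_P \sim \cH_P$ we then get
$$(\cK_X \otimes_X \cK_X) \boxtimes (\cK_Y \otimes_Y \cK_Y) \sim \cK_X \boxtimes \cK_Y.$$
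Restricting to $X$ gives $\cK_X \otimes_X \cK_X \sim \cK_X$. The other assumptions hold because $\overline{\cH_P} \cong \cH_P \prec \rL^2(M)$. The same argument applies to $\cK_Y$.
\end{proof}

The next lemma is the inductive step. It approximates a finite subset of $P$ by a product subalgebra, without losing the elements of $X$ and $Y$ that are already close to $P$.

\begin{lem} \label{step}
For every $\eps>0$ there is $\delta>0$, depending only on $\eps$, with the following property. Let $F \subset \Sa(P)$, $F_X \subset \Sa(X)$ and $F_Y \subset \Sa(Y)$ be finite sets with $F_X \cup F_Y \subset_\delta P$. Then there are von Neumann subalgebras $Z_X \subset X$, $Z_Y \subset Y$ and a unitary $v \in M$ such that
\begin{itemize}
\item[$(\rm i)$] $\cH_{Z_X \ovt Z_Y} \prec \cH_P$;
\item[$(\rm ii)$] $F_X \subset_\eps Z_X$ and $F_Y \subset_\eps Z_Y$;
\item[$(\rm iii)$] $vFv^* \subset_\eps Z_X \ovt Z_Y$, and $\|[v,x]\|_2 \leq \eps$ for $x \in F_X \cup F_Y$.
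\end{itemize}
\end{lem}
\begin{proof}
In this proof, a quantity is \emph{small} if it is bounded by a universal function of $\delta$ which tends to $0$ with $\delta$. Put $F_0=F_X \cup F_Y$. Let $\cC_X \supset X$ and $\cC_Y \supset Y$ be given by Proposition \ref{idempotent}, and put $\cC=\cC_X \ovt \cC_Y \supset M$. Extend $j$ to the embedding $\cC \to \cC \ovt \cC$ which sends $\cC_X$ to the first copy and $\cC_Y$ to the second.

\emph{Step 1: a unitary in $\widehat{M}$.} The tensor factor $j(P)$ satisfies $j(P) \lessdot \widehat{P}$ by Lemma \ref{factorization}. For $x \in F_0$, the element $j(x)$ is $x \otimes 1$ or $1 \otimes x$, so it is within $\delta$ of both $j(P)$ and $\widehat{P}$. Apply Proposition \ref{conjugation} to the set $j(F \cup \mathrm{E}_P(F_0)) \subset j(P)$. We get a unitary $w \in \widehat{M}$ such that
\begin{itemize}
\item $\dist(wj(x)w^*,\widehat{P})$ is small for $x \in F \cup F_0$;
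\item $\|[w,j(x)]\|_2$ is small for $x \in F_0$.
\end{itemize}

\emph{Step 2: two states on $\cC$.} We have $\cH_P \sim \cK_X \boxtimes \cK_Y \sim \rL^2(\cC)$ as $M$-bimodules. Lemma \ref{central states}(ii) gives faithful normal states on $\cC$ which extend the trace of $M$ and asymptotically commute with $P$. Their tensor squares extend the trace of $\widehat{M}$ and asymptotically commute with $\widehat{P}$. So we can choose one such state $\omega$ for which, with $\Omega=\omega \otimes \omega$,
\begin{itemize}
\item $\|[wj(x)w^*,\Omega^{1/2}]\|$ is small for $x \in F \cup F_0$;
\item $\|[x,\omega^{1/2}]\|$ is small for $x \in F_0$.
\end{itemize}
View $\rL^2(\cC \ovt \cC)$ as a $\cC$-bimodule through $j$. It is a multiple of $\rL^2(\cC)$. The vector $\xi=w^*\Omega^{1/2}$ is a coupling from $(\cC,\omega')$ to $(\cC,\omega_X \otimes \omega_Y)$, where
$$\omega'=\Omega(wj(\cdot)w^*), \qquad \omega_X=\omega|_{\cC_X}, \qquad \omega_Y=\omega|_{\cC_Y}.$$
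Both $\omega'$ and $\omega_X \otimes \omega_Y$ are faithful and extend the trace of $M$. They agree on the center of $\cC$, which commutes with $\xi$. For $x \in F_0$, the quantity $d_\xi(x,x)$ is small.

The vector $\xi w$ has left marginal $\omega'$ and almost commutes with $j(F \cup F_0)$. By Lemma \ref{central states}(i), $\|[x,\omega'^{1/2}]\|$ is small for $x \in F \cup F_0$. By the same lemma, $\|[x,\omega_X^{1/2}]\|$ is small for $x \in F_X$, and similarly for $Y$.

\emph{Step 3: passing to tracial algebras.} Apply Lemma \ref{flatten} to $\omega_X$ and $\omega_Y$. We get projections $p_X \in \widetilde{\cC}_X$ and $p_Y \in \widetilde{\cC}_Y$, with $R$-stable corners $N_X$ and $N_Y$, and couplings $\zeta_X$ and $\zeta_Y$. For $x \in F_X$, we get an element $y_0(x) \in \Sa(N_X)$ with $d_{\zeta_X}(x,y_0(x))$ small, and similarly for $Y$. Put
$$\widetilde{\cC}=\widetilde{\cC}_X \ovt \widetilde{\cC}_Y, \qquad p=p_X \otimes p_Y, \qquad N=p\widetilde{\cC}p=N_X \ovt N_Y.$$
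Apply the same lemma to $\omega'$, with $R^\infty \ovt R^\infty$ in place of $R^\infty$, to get $p' \in \widetilde{\cC}$. For central $z$ we have $\Tr(zp')=\omega'(z)=\Tr(zp)$, so $p'$ and $p$ are equivalent. Transporting by a partial isometry, we obtain a coupling $\zeta \in \rL^2(\widetilde{\cC})p$ from $(\cC,\omega')$ to $N$, and elements $y(x) \in \Sa(N)$ with $d_\zeta(x,y(x))$ small for $x \in F \cup F_0$.

The coupling $\eta=\overline{\zeta} \circ \xi \circ (\zeta_X \otimes \zeta_Y)$ from $N$ to itself is of class
$$p\big(\rL^2(\widetilde{\cC}) \otimes_\cC \rL^2(\widetilde{\cC})\big)p \prec p\rL^2(\widetilde{\cC})p=\rL^2(N),$$
where we used (B2) for $R^\infty$. By Lemma \ref{composition} and Step 2, $d_\eta(y(x),y_0(x))$ is small for $x \in F_0$. By Lemma \ref{unitary}, we can replace $\zeta$ by $\zeta u$ and $y(x)$ by $u^*y(x)u$, for a unitary $u \in N$, so that
\begin{equation} \label{product form}
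\|y(x)-y_0(x)\|_2 \text{ is small for } x \in F_0.
\end{equation}

\emph{Step 4: returning to $M$.} Consider the $N_X$-$X$-bimodule $\cG_X=p_X\rL^2(\widetilde{\cC}_X)$. By Proposition \ref{idempotent} and the amenability of $R^\infty$,
$$\rL^2(N_X) \prec \cG_X \otimes_X \overline{\cG_X} \qquad \text{and} \qquad \overline{\cG_X} \otimes_{N_X} \cG_X \prec \cK_X \prec \rL^2(X).$$
Proposition \ref{embedding} gives an embedding $\phi_X : N_X \to X$ with $\rL^2(\phi_X) \prec \cG_X$. View $\zeta_X$ as a coupling from $X$ to $N_X$. It is of class $\overline{\cG_X}$, so its composition with $\phi_X$ is of class $\rL^2(X)$. By Lemma \ref{unitary}, after conjugating $\phi_X$ by a unitary of $X$, we may assume that $\|\phi_X(y_0(x))-x\|_2$ is small for $x \in F_X$. Define $\phi_Y$ in the same way.

Put $Z_X=\phi_X(N_X)$, $Z_Y=\phi_Y(N_Y)$ and $\phi=\phi_X \otimes \phi_Y$. Then (ii) holds, and so does (i), because
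$$\cH_{\phi(N)}=\overline{\rL^2(\phi)} \otimes_N \rL^2(\phi) \prec \cK_X \boxtimes \cK_Y \sim \cH_P.$$
Finally, view $\zeta$ as a coupling from $M$ to $N$, of class $\overline{\cG_X} \boxtimes \overline{\cG_Y}$. Its composition with $\phi$ is of class $\cK_X \boxtimes \cK_Y \prec \rL^2(M)$. Lemma \ref{unitary} gives a unitary $v \in M$ such that $\|vxv^*-\phi(y(x))\|_2$ is small for $x \in F \cup F_0$. For $x \in F_0$, the element $\phi(y(x))$ is close to $\phi(y_0(x))$ by \eqref{product form}, hence close to $x$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
Every unitary conjugate of $P$ satisfies the standing assumptions, so Lemma \ref{step} applies to it. Fix a dense sequence $(x_n)_{n \geq 1}$ in $\Sa(P)$. We construct unitaries $u_n \in M$, increasing finite sets $E_n \subset \Sa(P)$, finite sets $F_{X,n} \subset \Sa(X)$ and $F_{Y,n} \subset \Sa(Y)$, and increasing constants $C_n \geq 1$. Put $\eps_n=8^{-n}/C_n$, let $\delta_n \leq \eps_n$ be given by Lemma \ref{step} for $\eps_n$, and put $F_n=F_{X,n} \cup F_{Y,n}$. We require the following, with universal implied constants.
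\begin{itemize}
\item[(a)] $F_n \subset_{\delta_n} u_nPu_n^*$.
\item[(b)] For $x \in E_n$, the element $u_nxu_n^*$ is within $O(2^{-n})$ of a sum $\sum_i \lambda_iy_iz_i$, where $y_i \in F_{X,n}$, $z_i \in F_{Y,n}$ and $\sum_i |\lambda_i| \leq C_n$.
\item[(c)] For $x \in E_n$, we have $\|u_{n+1}xu_{n+1}^*-u_nxu_n^*\|_2=O(2^{-n})$.
\item[(d)] Every element of $F_{X,n}$ is within $\eps_n$ of $F_{X,n+1}$, and similarly for $Y$.
\item[(e)] Every element of $F_n$ is within $O(2^{-n})$ of $u_{n+1}E_{n+1}u_{n+1}^*$.
\end{itemize}

Start with $u_0=1$, $C_0=1$ and empty sets. Given the data at stage $n$, put
$$E_{n+1}=E_n \cup \{x_{n+1}\} \cup \mathrm{E}_P(u_n^*F_nu_n).$$
Apply Lemma \ref{step} to $u_nPu_n^*$ and the sets $u_nE_{n+1}u_n^*$, $F_{X,n}$ and $F_{Y,n}$. We get $Z=Z_X \ovt Z_Y$ and $v$. For $x \in E_{n+1}$, put $x'=vu_nxu_n^*v^*$, which is within $\eps_n$ of $Z$. Choose finite sets $F_{X,n+1} \subset \Sa(Z_X)$ and $F_{Y,n+1} \subset \Sa(Z_Y)$ satisfying (d), and a constant $C_{n+1} \geq C_n$, such that every $x'$ is within $2\eps_n$ of a sum as in (b) at stage $n+1$. This determines $\delta_{n+1}$.

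Now apply Proposition \ref{conjugation} to $Z$, the target $vu_nPu_n^*v^*$, the set $F_{n+1} \cup \{\mathrm{E}_Z(x') \mid x \in E_{n+1}\}$ and $\eta=\delta_{n+1}$. We get a unitary $u$, and we put $u_{n+1}=u^*vu_n$. Then (a) holds at stage $n+1$. Since $\mathrm{E}_Z(x')$ is within $\eps_n$ of the target,
$$\|u_{n+1}xu_{n+1}^*-x'\|_2 \leq 2\eps_n+7(2\eps_n)^{1/3}=O(2^{-n}) \qquad (x \in E_{n+1}).$$
This gives (b) at stage $n+1$. The unitary $v$ moves each element of $F_n$ by at most $\eps_n$, and each sum in (b) at stage $n$ by at most $2C_n\eps_n$. Together with (a) and (b) at stage $n$, this gives (c) and (e).

By (c), $\Ad(u_n)|_P$ converges pointwise to an embedding $\theta : P \to M$. Put $A'=\theta(P) \cap X$ and $B'=\theta(P) \cap Y$. Let $y \in F_{X,n}$. By (d), there is a Cauchy sequence $y_m \in F_{X,m}$, $m \geq n$, which starts at $y$ and whose limit is within $2\eps_n$ of $y$. By (e) and (c), $\dist(y_m,\theta(P)) \to 0$. So $F_{X,n} \subset_{2\eps_n} A'$, and similarly $F_{Y,n} \subset_{2\eps_n} B'$. By (b) and (c),
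$$\dist(\theta(x),A' \ovt B') \leq O(2^{-n})+4C_n\eps_n \qquad (x \in E_n).$$
Hence $\theta(P)=A' \ovt B'$, and $P=A \ovt B$ with $A=\theta^{-1}(A')$ and $B=\theta^{-1}(B')$. The vectors $u_n^* \otimes u_n \in \cH_X$ have tracial marginals and asymptotically commute with $A$. Thus $A \lessdot X$, and in the same way $B \lessdot Y$.
\end{proof}

\section{Factors of finite rank}

In this section we verify the hypothesis of Theorem \ref{splitting} for factors of finite rank, and we deduce Theorem \ref{main} and Corollary \ref{cancellation}.

By definition, if $P \in \TF(M)$, then all but at most $\rk(P)$ members of a commuting family in $\TF(M)$ are orthogonal to $P$. Lemma \ref{calculus} shows that amenable factors have rank $0$ and that
$$\rk(P) \leq \rk(P \ovt Q) \leq \rk(P)+\rk(Q).$$
We first observe that commutation can be replaced by orthogonality.

\begin{lem} \label{orthogonal family}
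Let $P,X^1,\dots,X^n \in \TF(M)$, and suppose that $X^i \perp X^k$ for all $i \neq k$. Then $X^i \perp P$ for all but at most $\rk(P)$ indices $i$.
\end{lem}
\begin{proof}
Tensor $M$ with a new copy $Y^i$ of each $X^i$, and let $\alpha_i$ be the automorphism which flips $X^i$ and $Y^i$. For $k \neq i$, it fixes $Y^k$, and $\alpha_i(X^k) \approx X^k$ by items (ii) and (iii) of Lemma \ref{calculus}. So $\alpha=\alpha_n \cdots \alpha_1$ satisfies $\alpha(X^k) \approx Y^k$ for all $k$. The tensor factors $\alpha^{-1}(Y^k) \approx X^k$ commute, and we apply the definition of the rank to them.
\end{proof}

\begin{lem} \label{symmetry}
Let $P,X \in \TF(M)$, with $P$ of finite rank. If $P \perp X$, then $X \perp P$.
\end{lem}
\begin{proof}
Take $n>\rk(P)$ and consider $P \ovt P^c_1 \ovt \cdots \ovt P^c_n$. Let $X^i$ be the copy of $X$ in $P \ovt P_i^c \cong M$. For $k \neq i$, we have $P \ovt P_k^c \perp X^i$ by Lemma \ref{calculus}(iv), hence $X^k \perp X^i$. By Lemma \ref{orthogonal family}, some $X^i$ is orthogonal to $P$. This means that $X \perp P$.
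\end{proof}

Thus in a factor of finite rank, $\perp$ is symmetric. In particular, it is invariant under $\approx$ in both variables, and Lemma \ref{calculus}(ii) applies in both variables.

\begin{thm} \label{flips}
Let $M$ be a $\II_1$ factor of finite rank. Then $\sigma_X(\widehat{P}) \approx \widehat{P}$ for all $P,X \in \TF(M)$.
\end{thm}
\begin{proof}
Consider all the ways of choosing factors $N'$ and $N''$ of finite rank and of decomposing each of $X \ovt N'$ and $X^c \ovt N''$ into finitely many tensor factors. At most $\rk(P)$ of the pieces fail to be orthogonal to $P$. Make a choice for which this number is maximal. Replace $M$ by $M \ovt N' \ovt N''$ and $X$ by $X \ovt N'$, which does not change $\sigma_X(\widehat{P})$. Now $\sigma_X$ is a product of flips of pieces, so it suffices to show that $\sigma_W(\widehat{P}) \approx \widehat{P}$ for every piece $W$. All the factors used below have finite rank.

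If $W \perp P$, then $\widehat{P} \perp \widehat{W}$ and Lemma \ref{calculus}(iii) applies. So suppose that $W \not\perp P$, and put $Q=P^c$. In $\widehat{M}$ we have
$$W_1 \ovt W_2^c=\sigma_W(P_2) \ovt \sigma_W(Q_2).$$
Identify $M$ with $M_1$. By adjoining $W_2^c$ to $N'$ or $N''$, we can replace the piece $W$ by the two factors on the right. By maximality, one of them is orthogonal to $P_1$.

Suppose that $\sigma_W(P_2) \perp P_1$. In $W \ovt W_1^c \ovt \cdots \ovt W_n^c$, let $P^i$ be the copy of $P$ in $W \ovt W_i^c \cong M$. Our assumption says that the $P^i$ are pairwise orthogonal. For $n>\rk(W)$, Lemma \ref{orthogonal family} gives $P \perp W$, a contradiction.

Hence $\sigma_W(Q_2) \perp P_1$. Applying $\sigma_W$, or exchanging the two copies of $M$, we get
\begin{equation} \label{cross}
\sigma_W(P_1) \perp Q_2 \qquad \text{and} \qquad \sigma_W(Q_1) \perp P_2.
\end{equation}
We show that also $\sigma_W(P_1) \perp Q_1$. Work in $M_1 \ovt M_2 \ovt M_3$, and let $\sigma^{ik}$ denote a flip between the copies $i$ and $k$. By \eqref{cross}, $\sigma_W^{12}(P_1) \perp Q_2 \ovt Q_3$ and $\sigma_W^{12}(Q_1) \perp P_2 \ovt P_3$. By Lemma \ref{calculus}(iii),
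\begin{align*}
\sigma_P^{23}\sigma_W^{12}(P_1) &\approx \sigma_P^{23}\sigma_Q^{23}\sigma_W^{12}(P_1)=\sigma_W^{13}(P_1),\\
\sigma_P^{23}\sigma_W^{12}(Q_1) &\approx \sigma_W^{12}(Q_1).
\end{align*}
The two factors on the left commute, so $\sigma_W^{13}(P_1) \perp \sigma_W^{12}(Q_1)$. The automorphism $\sigma_W^{12}$ fixes $\sigma_W^{13}(P_1) \subset W_1^c \ovt W_3$ pointwise. Applying it gives $\sigma_W^{13}(P_1) \perp Q_1$, as we wanted.

Therefore $\sigma_W(P_1) \perp \widehat{Q}$, and by symmetry $\sigma_W(P_2) \perp \widehat{Q}$. So $\sigma_W(\widehat{P}) \perp \widehat{Q}$, that is, $\sigma_W(\widehat{P}) \lessdot \widehat{P}$. The converse relation follows because $\sigma_W$ is an involution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A decomposition of $M \ovt R$ into nonamenable factors has length at most $\rk(M \ovt R)=\rk(M)$. Take one of maximal length $n$ and tensor each of its terms with $R$. Since $R \cong R^{\ovt (n+1)}$, we get a decomposition of $M \ovt R$ into $n$ nonamenable McDuff factors. They are semi-prime by maximality. Now let $P_1,\dots,P_n$ be any decomposition into semi-prime McDuff factors.

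(i) Let $M \ovt R=X \ovt Y$. By Theorems \ref{flips} and \ref{splitting}, $P_i=A \ovt B$ with $A \lessdot X$ and $B \lessdot Y$. One of $A$ and $B$ is amenable, so $P_i \lessdot X$ or $P_i \lessdot Y$ by Lemma \ref{calculus}(v). Choose a partition $I \sqcup J$ with $P_i \perp Y$ for $i \in I$ and $P_i \perp X$ for $i \in J$. Then $P_I \perp Y$ and $P_J \perp X$. By symmetry of $\perp$, these two relations say that $X \approx P_I$ and $Y \approx P_J$.

If $X$ and $Y$ are nonamenable, then $I$ and $J$ are nonempty, so $P_I$ and $P_J$ are McDuff. If $X$ and $Y$ are also McDuff, Corollary \ref{isomorphism} gives isomorphisms $X \to P_I$ and $Y \to P_J$. Let $\theta$ be their tensor product.

(ii) By (i) and Corollary \ref{isomorphism}, we have $Q_j \approx P_{I_j}$ and $Q_j \cong P_{I_j}$ for some nonempty set $I_j$. Since $Q_j$ is semi-prime, $I_j$ is a singleton. If $I_j=I_k$ with $j \neq k$, then $Q_j \lessdot Q_k \subset Q_j^c$, which forces $Q_j$ to be amenable. So the $I_j$ are distinct and $m \leq n$. By symmetry $m=n$, and we take the tensor product of the isomorphisms.
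\end{proof}

\begin{proof}[Proof of Corollary \ref{cancellation}]
(i) By Theorem \ref{main}, the isomorphism classes of McDuff factors of finite rank form a free commutative monoid. Cancellation and uniqueness of roots hold in such a monoid, so $N \ovt R \cong N' \ovt R$. For full factors, this implies stable isomorphism by \cite[Theorem 5.1]{Po06}.

(ii) Let $X$ be a tensor factor of $P_1 \ovt \cdots \ovt P_n$. Theorem \ref{main}(i), applied to the decomposition $\ovt_i (P_i \ovt R)$, gives $X \approx P_I$ for some $I$. Both factors are full or finite dimensional, so they are stably unitarily conjugate by \cite[Lemma 5.2 and Proposition 3.5]{IM19}.
\end{proof}

\section{Crossed products by graph products}

In this section we prove Theorem \ref{examples}. Here $A \preceq B$ denotes Popa's intertwining relation. Relative amenability inside a crossed product is taken in the sense of \cite{OP07}: a subalgebra $A \subset q\cM q$ is amenable relative to $B$ if $\rL^2(\cM)q \prec \rL^2(\cM) \otimes_B \rL^2(\cM)q$ as $\cM$-$A$-bimodules. We use the following results, in which $\cM$ is tracial, $A \subset q\cM q$, and $D$ is the algebra generated by the normalizer of $A$ in $q\cM q$.
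\begin{itemize}
\item[(D1)] If $\cM=B \rtimes H$ with $H$ hyperbolic and $A$ is amenable, then $A \preceq B$ or $D$ is amenable relative to $B$ \cite[Theorem 1.4]{PV12}. This is trivially true when $H$ is amenable.
\item[(D2)] If $\cM=M_1 *_B M_2$ and $A$ is amenable, then $A \preceq B$, or $D \preceq M_i$ for some $i$, or $D$ is amenable relative to $B$ \cite[Theorem A]{Va13}.
\item[(D3)] If $\cM=M_1 *_B M_2$, $A \preceq M_1$ and $A \not\preceq B$, then $D \preceq M_1$. This is a standard consequence of \cite[Theorem 1.1]{IPP05}.
\item[(D4)] If $A \preceq B$, there is a nonzero projection $z \in D' \cap q\cM q$ such that $Az$ is amenable relative to $B$ \cite[Lemmas 2.4 and 2.6]{DHI17}.
\end{itemize}
The use of (D2) to control commuting subalgebras of graph products is not new; see for instance \cite[Section 4]{HI25}.

\begin{proof}[Proof of Theorem \ref{examples}]
Let $V$ be the vertex set, and let $G_U$ be the subgroup generated by the vertex groups in $U \subset V$. Let $M \subset p(B \rtimes G)p$. We argue by induction on $d=|V|$. For $d=0$, the factor $M$ is amenable. If $M \preceq B \rtimes G_U$ for a proper subset $U$, then $M$ embeds in a corner of $(B \otimes \mathbf{M}_k(\mathbf{C})) \rtimes G_U$ for some $k$, and the induction hypothesis applies. So we assume that there is no such $U$.

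Let $M \ovt N=X_1 \ovt \cdots \ovt X_n$. Put $\cM_U=(B \ovt N) \rtimes G_U$ and $\cM=\cM_V$. The relative commutant of $M \ovt N$ in $p\cM p$ is $M' \cap p(B \rtimes G)p$.

\begin{newclaim}
Let $v \in V$, let $i \neq k$, and let $z$ be a nonzero projection in this relative commutant. There is a nonzero projection $z' \leq z$ in it such that $X_iz'$ or $X_kz'$ is amenable relative to $\cM_{V \setminus v}$.
\end{newclaim}

By (D4), we may assume that neither $X_iz$ nor $X_kz$ intertwines into $\cM_{V \setminus v}$. By \cite[Corollary F.14]{BO08}, there is an abelian subalgebra $A \subset X_iz$ with $A \not\preceq \cM_{V \setminus v}$. It commutes with $X_kz$. If $v$ is adjacent to all other vertices, then $\cM=\cM_{V \setminus v} \rtimes G_v$ and (D1) proves the claim.

Otherwise, let $L$ be the set of neighbors of $v$. Then $L \cup v \neq V$ and $\cM=\cM_{V \setminus v} *_{\cM_L} \cM_{L \cup v}$. By (D2), either $X_kz$ is amenable relative to $\cM_L$, which proves the claim, or $X_kz \preceq \cM_{L \cup v}$. In the second case, (D3) gives $(M \ovt N)z \preceq \cM_{L \cup v}$. Then $M \preceq B \rtimes G_{L \cup v}$, contrary to our assumption. The claim is proved.

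Applying the claim finitely many times, we find one nonzero $z$ such that, for each $v$, at most one $X_iz$ fails to be amenable relative to $\cM_{V \setminus v}$. So all but at most $d$ of the $X_iz$ are amenable relative to every $\cM_{V \setminus v}$. Fix such an $i$, and put $\cH_v=\rL^2(\cM) \otimes_{\cM_{V \setminus v}} \rL^2(\cM)$. This is the bimodule associated with the representation of $G$ on $\ell^2(G/G_{V \setminus v})$. Iterating the relations $\rL^2(\cM)z \prec \cH_vz$, we get
$$\rL^2(\cM)z \prec \cH_{v_1} \otimes_\cM \cdots \otimes_\cM \cH_{v_d}z$$
as $\cM$-$X_i$-bimodules, where $V=\{v_1,\dots,v_d\}$. The fusion product on the right is associated with the action of $G$ on $\prod_v G/G_{V \setminus v}$.

This action is free. Indeed, let $\rho_v : G \to G_{V \setminus v}$ be the canonical retraction. If $g$ has a fixed point, then $g$ is conjugate to $\rho_v(g)$ for every $v$, hence to $\rho_{v_1} \cdots \rho_{v_d}(g)=1$.

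So the fusion product is a multiple of $\rL^2(\cM) \otimes_{B \ovt N} \rL^2(\cM)$. Since $B$ is amenable, it is weakly contained in $\rL^2(\cM) \otimes_N \rL^2(\cM)$. The compression of this last bimodule by $z$ is, as an $M \ovt N$-bimodule, contained in a multiple of $\rL^2(M \ovt N) \otimes_N \rL^2(M \ovt N)$. We conclude that $X_i \lessdot N$ in $M \ovt N$.
\end{proof}

\begin{example} \label{ME}
Let $G$ be as in Theorem \ref{examples}, and let $\Lambda$ be measure equivalent to a subgroup $H<G$. Let $\Lambda \curvearrowright B_0$ be a trace preserving action on an amenable algebra. Inducing the action through a coupling embeds $B_0 \rtimes \Lambda$ in a corner of a crossed product $B_1 \rtimes H$ with $B_1$ amenable. By co-induction, $B_1 \rtimes H \subset (\ovt_{G/H} B_1) \rtimes G$. So every $\II_1$ subfactor of $B_0 \rtimes \Lambda$ has finite rank, and Theorem \ref{main} applies to all the nonamenable ones.

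This covers all subgroups of right-angled Artin groups. It covers finitely generated Coxeter groups, which are virtually such subgroups \cite{HW10}. It also covers the groups $\mathrm{PSL}_2(\mathbf{Z}[1/p])$ and all lattices in products of connected rank one simple Lie groups with finite center, which are measure equivalent to products of hyperbolic groups (see \cite{DHI17}).
\end{example}

\begin{thebibliography}{BMO19}

\bibitem[AD95]{AD95} {\sc C. Anantharaman-Delaroche}, {\it Amenable correspondences and approximation properties for von Neumann algebras.} Pacific J. Math. {\bf 171} (1995), 309--341.

\bibitem[Ar77]{Ar77} {\sc H. Araki}, {\it Relative entropy for states of von Neumann algebras {\rm II}.} Publ. Res. Inst. Math. Sci. {\bf 13} (1977), 173--192.

\bibitem[BMO19]{BMO19} {\sc J. Bannon, A. Marrakchi, N. Ozawa}, {\it Full factors and co-amenable inclusions.} Comm. Math. Phys. {\bf 378} (2020), 1107--1121.

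\bibitem[BO08]{BO08} {\sc N. P. Brown, N. Ozawa}, {\it $\mathrm{C}^*$-algebras and finite-dimensional approximations.} Graduate Studies in Mathematics {\bf 88}, Amer. Math. Soc., 2008.

\bibitem[Ch26]{Ch26} {\sc I. Chifan}, {\it Primeness for von Neumann algebras arising from negatively curved groups.} Preprint (2026). {\tt arXiv:2612.21612}

\bibitem[CDI26]{CDI26} {\sc I. Chifan, D. Drimbe, A. Ioana}, {\it Property {\rm (T)} groups with arbitrarily long direct product decompositions.} Preprint (2026). {\tt arXiv:2612.06551}

\bibitem[Co76]{Co76} {\sc A. Connes}, {\it Classification of injective factors.} Ann. of Math. {\bf 104} (1976), 73--115.

\bibitem[DHI17]{DHI17} {\sc D. Drimbe, D. Hoff, A. Ioana}, {\it Prime $\II_1$ factors arising from irreducible lattices in products of rank one simple Lie groups.} J. Reine Angew. Math. {\bf 757} (2019), 197--246.

\bibitem[GK96]{GK96} {\sc L. Ge, R. Kadison}, {\it On tensor products of von Neumann algebras.} Invent. Math. {\bf 123} (1996), 453--466.

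\bibitem[Ha85]{Ha85} {\sc U. Haagerup}, {\it A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space.} J. Funct. Anal. {\bf 62} (1985), 160--201.

\bibitem[HW10]{HW10} {\sc F. Haglund, D. T. Wise}, {\it Coxeter groups are virtually special.} Adv. Math. {\bf 224} (2010), 1890--1903.

\bibitem[Ho15]{Ho15} {\sc D. Hoff}, {\it Von Neumann algebras of equivalence relations with nontrivial one-cohomology.} J. Funct. Anal. {\bf 270} (2016), 1501--1536.

\bibitem[HI25]{HI25} {\sc C. Horbez, A. Ioana}, {\it Rigidity for graph product von Neumann algebras.} Preprint (2025). {\tt arXiv:2508.03662}

\bibitem[IPP05]{IPP05} {\sc A. Ioana, J. Peterson, S. Popa}, {\it Amalgamated free products of weakly rigid factors and calculation of their symmetry groups.} Acta Math. {\bf 200} (2008), 85--153.

\bibitem[Is16]{Is16} {\sc Y. Isono}, {\it On fundamental groups of tensor product $\II_1$ factors.} J. Inst. Math. Jussieu {\bf 19} (2020), 1121--1139.

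\bibitem[Is17]{Is17} {\sc Y. Isono}, {\it Unique prime factorization for infinite tensor product factors.} J. Funct. Anal. {\bf 276} (2019), 2245--2278.

\bibitem[IM19]{IM19} {\sc Y. Isono, A. Marrakchi}, {\it Tensor product decompositions and rigidity of full factors.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 55} (2022), 109--139. {\tt arXiv:1905.09974}

\bibitem[OP03]{OP03} {\sc N. Ozawa, S. Popa}, {\it Some prime factorization results for type $\II_1$ factors.} Invent. Math. {\bf 156} (2004), 223--234.

\bibitem[OP07]{OP07} {\sc N. Ozawa, S. Popa}, {\it On a class of $\II_1$ factors with at most one Cartan subalgebra.} Ann. of Math. {\bf 172} (2010), 713--749.

\bibitem[Po06]{Po06} {\sc S. Popa}, {\it On Ozawa's property for free group factors.} Int. Math. Res. Not. (2007), Art. ID rnm036.

\bibitem[PV12]{PV12} {\sc S. Popa, S. Vaes}, {\it Unique Cartan decomposition for $\II_1$ factors arising from arbitrary actions of hyperbolic groups.} J. Reine Angew. Math. {\bf 694} (2014), 215--239.

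\bibitem[Va13]{Va13} {\sc S. Vaes}, {\it Normalizers inside amalgamated free product von Neumann algebras.} Publ. Res. Inst. Math. Sci. {\bf 50} (2014), 695--721.

\bibitem[Vo91]{Vo91} {\sc D. Voiculescu}, {\it Limit laws for random matrices and free products.} Invent. Math. {\bf 104} (1991), 201--220.

\end{thebibliography}

\end{document}
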